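# Exact Controllability to Trajectories for Systems of Conservation Laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when two entropy weak solutions of a hyperbolic system can be joined by boundary controls. Under a sign condition on the second derivative of the flux, we prove that any two solutions with small total variation can be joined exactly, in a fixed time. The target may contain dense sets of shocks and of centered rarefactions. The condition covers isentropic gas dynamics and the full Euler equations with $\gamma<5/3$, and it is necessary for nondegenerate $2\times2$ systems. For the isentropic Euler equations we prove a global version, in which both solutions may have arbitrarily large total variation.

## 1 - Introduction

We study the system of $n$ conservation laws
$$u_t+f(u)_x=0,\qquad t\ge 0,\quad x\in\,]a,b[\,,\tag{1.1}$$
controlled through its boundary values. The flux is smooth near a state $u^*$. The matrix $A(u)=Df(u)$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, none of which vanishes. Each characteristic field is genuinely nonlinear or linearly degenerate. The eigenvectors are normalized by
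$$l_i\cdot r_j=\delta_{ij},\qquad D\lambda_i\cdot r_i\equiv1\quad\text{if the $i$-th field is genuinely nonlinear.}\tag{1.2}$$

An *entropy weak solution* is a distributional solution, continuous in time with values in $\mathbf L^1$, whose jumps are Lax shocks or contact discontinuities, outside a set of zero length. Its size is measured by
$$N(u)\doteq\sup_t\Big(\|u(t)-u^*\|_{\mathbf L^\infty}+\mathrm{Tot.Var.}\{u(t)\}\Big).$$
As in [5], all boundary values are available as controls. A controlled trajectory is thus simply a solution on the open strip. Given $u(0)=\phi$, the basic problem is to find the set $\mathcal R(T)$ of states which can be reached at time $T$.

For a linear system, every state is reachable once the waves have had time to cross the interval. The same is true locally for $\mathcal C^1$ solutions [11], and for $BV$ solutions of linearly degenerate systems [12]. It fails in the presence of a genuinely nonlinear field, because positive waves decay. The natural question is then whether one can reach the states visited by *other solutions*. This property is called controllability to trajectories. For scalar equations it is studied in [7]. For scalar convex laws and Temple systems, the attainable profiles are described by Oleinik-type inequalities [3, 2].

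Much less is known when shocks generate waves of other families. Bressan and Coclite [5] proved asymptotic stabilization, but found $2\times2$ systems for which even the constants are not reachable in finite time. They regarded a complete description of $\mathcal R(T)$ as out of reach. For isentropic gas dynamics, Glass [8] steered data with small variation to targets satisfying one-sided Lipschitz conditions. For the full Euler equations he reached constant states [9]. Recently Zhuo, Liu and Huang characterized controllability to constants, by a curvature criterion when $n=2$ and by a limit of linear programs in general [15]. They also reached constants in Lagrangian gas dynamics for every adiabatic exponent [16].

A general trajectory is not among these targets. In a gas, the merging of two shocks can create a centered rarefaction, and such mergers can be dense in the $t$-$x$ plane. A solution starting from different data must reproduce the effect of all of them exactly. We show that this can be done under the following assumption.

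**(C)** At most one field is linearly degenerate. There is a genuinely nonlinear family $k$ such that, at the state $u^*$,
$$l_i\cdot D^2f(r_k,r_k)>0\qquad\text{for all } i=1,\dots,n.\tag{1.3}$$

The orientation of a linearly degenerate eigenvector is free, so for that field (1.3) only requires a nonzero coefficient. For the other fields, it says that two merging $k$-shocks emit rarefactions.

**Theorem 1.** *Assume (C), and fix $T_0>(b-a)/|\lambda_k(u^*)|$. There exists $T>T_0$ such that, for every $\eta>0$, the following holds with some $\delta>0$. Let $u^0,u^1$ be entropy weak solutions of (1.1), defined for $t\in[0,T_0]$ and $t\in[T-T_0,T]$ respectively, with $N(u^0),N(u^1)\le\delta$. Then there is an entropy weak solution $u$ on $[0,T]\times[a,b]$, with $N(u)\le\eta$, such that*
$$u(t)=u^0(t)\ \text{ for $t$ near }0,\qquad u(t)=u^1(t)\ \text{ for $t$ near }T.\tag{1.4}$$

Every $\phi$ close to $u^*$ in $BV$ is the initial value of some $u^0$. Hence $\mathcal R(T)$ contains every state with a small past of duration $T_0$. Conversely, every state in $\mathcal R(T)$ has a past of this duration. Apart from the size constraints, *the reachable set does not depend on the initial data, and consists of the states which have a past longer than one crossing time.*

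Condition (C) holds for the $p$-system and the isentropic Euler equations. It also holds for the full Euler equations of a polytropic gas with $1<\gamma<5/3$ (Remark 1). For two equations it is sharp.

**Corollary 1.** *Let $n=2$, with both fields genuinely nonlinear and $\lambda_1<0<\lambda_2$. Assume that $l_2\cdot D^2f(r_1,r_1)$ and $l_1\cdot D^2f(r_2,r_2)$ do not vanish at $u^*$. Then the system is controllable to trajectories, in the sense of Theorem 1, if and only if one of these two numbers is positive.*

Indeed, $l_i\cdot D^2f(r_k,r_k)=(\lambda_k-\lambda_i)\,l_i\cdot(Dr_k\,r_k)$ for $i\ne k$. If both numbers are negative, this identity gives hypothesis (H) of [5], for a suitable orientation of the plane. By [5, Theorem 2], some arbitrarily small data then cannot be steered to a constant by solutions of small variation. See also [15, Theorem 2.1].

Our second result is global. It concerns the system
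$$\rho_t+(\rho v)_x=0,\qquad(\rho v)_t+\big(\rho v^2+p(\rho)\big)_x=0,\qquad p(\rho)=\rho^\gamma/\gamma,\quad\gamma>1.\tag{1.5}$$
Here an entropy solution is a bounded weak solution, continuous in time with values in $\mathbf L^1$, which satisfies the energy inequality. No restriction is placed on the signs of the characteristic speeds.

**Theorem 2.** *For every $M\ge1$ and $T_0>0$ there exists $T>T_0$ with the following property. Let $u^0,u^1$ be entropy solutions of (1.5), defined for $t\in[0,T_0]$ and $t\in[0,T]$ respectively, both satisfying*
$$M^{-1}\le\rho\le M,\qquad|v|\le M,\qquad\mathrm{Tot.Var.}\{(\rho,v)(t)\}\le M.\tag{1.6}$$
*Then there is an entropy solution on $[0,T]\times[a,b]$ for which (1.4) holds. It may contain vacuum at intermediate times.*

The idea of sweeping the interval with a shock, whose strength is modulated from the boundary, is due to Glass [8]. It is also used in [9, 15, 16], and a smooth region of expansive waves behind the shock appears in [16]. Our main observation is that a sweep can be constructed for solutions running in *either* direction of time, with only one additional shock, whose orientation can be chosen. The sweep which erases $u^0$, applied to $u^1$ with time reversed, therefore writes $u^1$.

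For $n\ge3$, transversal interactions behind the shock create compression waves, which must be compensated in advance. We do this by a fixed point argument for a lower semicontinuous multifunction. For large data, the shock curve is selected by a flux argument in phase space.

Several questions remain open. For $n\ge3$ we do not claim that (C) is necessary. The full Euler equations with $\gamma\ge5/3$ are not covered, nor are controls acting on only some of the boundary conditions.

In the sequel, the *reversal* of a function $u$ on $[0,t_0]\times[a,b]$ is $u(t_0-t,\,a+b-x)$. Reversal preserves weak solutions and contact discontinuities, while it exchanges admissible and non-admissible shocks. The letters $C,c_0$ denote positive constants, which may change from line to line.

We shall also use [5, Lemma 1]. On a compact connected set of states where no characteristic speed vanishes, any two constants $\omega,\omega'$ can be joined in a uniformly bounded time. If they are close, the solution consists of two successive Riemann fans, of size $O(|\omega-\omega'|)$.

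## 2 - Gluing solutions along a shock

Let $\bar u$ be a weak solution on $[0,T_0]\times[a,b]$, with values in a compact convex set and with uniformly bounded total variation in $x$. The equation implies $|D\bar u|\le C|D_x\bar u|$ as measures.

A superscript $\nu$ will denote convolution in $(t,x)$ with a radial mollifier supported in the disc of radius $\nu$. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on the unit disc and supported in the disc of radius $2$. At distance greater than $2\nu$ from the boundary, set
$$g_\nu\doteq\nu^{-2}\chi(\cdot/\nu)*|D\bar u|.$$
By the Poincaré inequality, for every Lipschitz map $F$,
$$|\nabla\bar u^\nu|\le Cg_\nu,\qquad\big|F(\bar u)^\nu-F(\bar u^\nu)\big|\le C\nu g_\nu.\tag{2.1}$$

**Lemma 1.** *For a sequence $\nu\to0$, let $x=\zeta_\nu(t)$ be equi-Lipschitz curves. Let $V_\nu$ be uniformly bounded, locally Lipschitz solutions, defined on the part of the strip to the left of these curves. Assume that there are intervals $J_\nu\subset\,]0,T_0[$, over which the curves lie in the domain of $g_\nu$, such that:*

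*(i) $\zeta_\nu\le a+o(1)$ before $J_\nu$, and $\zeta_\nu\ge b-o(1)$ after $J_\nu$.*

*(ii) For $t\in J_\nu$, the values of $V_\nu$ and $\bar u^\nu$ at $(t,\zeta_\nu(t))$ satisfy the Rankine-Hugoniot equations, with a speed which differs from $\dot\zeta_\nu(t)$ by at most $C\nu g_\nu$.*

*(iii) $\int_{J_\nu}g_\nu(t,\zeta_\nu(t))\,dt\le C$.*

*If $\zeta_\nu\to\zeta$ uniformly and $V_\nu\to V$ a.e., then the function $u$ equal to $V$ for $x<\zeta(t)$ and to $\bar u$ for $x>\zeta(t)$ is a weak solution. If $\bar u$ and all the jumps in (ii) satisfy an entropy inequality, so does $u$. The same holds for the opposite inequality.*

**Proof.** Consider the pair equal to $(V_\nu,f(V_\nu))$ on the left of the curve and to $(\bar u^\nu,f(\bar u)^\nu)$ on the right. It is divergence free on each side. Test it against a function compactly supported in the open strip. For small $\nu$, by (i), only an integral along the curve over $J_\nu$ remains. By (ii), (iii) and (2.1), this integral is $O(\nu)$. The same computation applies to an entropy pair, with additional terms of the assumed sign. ∎

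For small solutions, (iii) holds for all curves in a suitable class. We use the uniqueness theorem of Bressan and De Lellis [6] in its local form, stated in [15, Proposition 4.1(ii)]. Namely, on every triangle of determinacy with base inside the strip, an entropy weak solution of small size coincides with the limit of the front tracking approximations having the same data on the base, extended by constants.

**Lemma 2.** *Let $s^\sharp>(b-a)/T_0$ be different from all the $\lambda_i(u^*)$, and let $r>0$ be small. There are constants $C,L$ such that the following holds for all small $\delta$. Let $\bar u$ be an entropy weak solution on $[0,T_0]\times[a,b]$ with $N(\bar u)\le\delta$, or the reversal of such a solution. Then there exist $0<t_1<t_2<T_0$, with $\big|\frac{b-a}{t_2-t_1}-s^\sharp\big|\le r/2$, such that*
$$\int_{t_1+L\nu}^{t_2-L\nu}g_\nu(t,\zeta(t))\,dt\le C\delta\tag{2.2}$$
*for all small $\nu$ and all curves with $\zeta(t_1)=a$, $\zeta(t_2)=b$ and $|\dot\zeta-s^\sharp|\le r$.*

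**Proof.** The conclusion is invariant under reversal, so we may assume that $\bar u$ is entropic.

**1.** Consider a triangle of determinacy, and let $V_0$ be the total variation on its base. In a front tracking approximation, all speeds differ from $\dot\zeta$ by at least $c_0$. Take the total strength of the fronts which approach the curve, and add a large multiple of the Glimm interaction potential. This quantity does not increase at interactions. When a front crosses the curve, it decreases by the strength of that front (compare [1] and [4, Chapter 7]). The total strength of the crossing fronts is therefore at most $CV_0$.

Apply this to the translates $\zeta+z$, integrate over $|z|\le C\nu$, and pass to the limit by lower semicontinuity. If the $2\nu$-neighborhood of the arc over an interval $J$ lies in the triangle, its $|D\bar u|$-measure is at most $C\nu V_0$. Hence
$$\int_Jg_\nu(t,\zeta(t))\,dt\le CV_0.\tag{2.3}$$

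**2.** Restrict $t_1,t_2$ to two fixed short intervals inside $]0,T_0[$, on which the required bound on the slope holds. The distance of $\zeta(t)$ from $\{a,b\}$ is comparable to $d(t)=\min\{t-t_1,\,t_2-t\}$. Partition $]t_1,t_2[$ into intervals $J$ whose length is comparable to a small multiple of $d$ on $J$.

Around the arc over $J$, center a box $B_J$ of duration $6|J|$ and width $C|J|$. These boxes lie in the rectangle and have bounded overlap. Their distance from the lateral boundary is comparable to $|J|$.

Take $L$ large, and suppose that $J$ meets $[t_1+L\nu,t_2-L\nu]$. Then every horizontal section in the lowest sixth of $B_J$ can serve as a base in (2.3). Averaging over these sections gives the bound $C|J|^{-1}|D_x\bar u|(B_J)$. Summing over $J$, we bound the integral in (2.2) by $C\big(\Phi_a(t_1)+\Phi_b(t_2)\big)$, where
$$\Phi_a(t')\doteq\iint_{|t-t'|\le C(x-a)}\frac{d|D_x\bar u|}{x-a},\qquad\Phi_b(t')\doteq\iint_{|t-t'|\le C(b-x)}\frac{d|D_x\bar u|}{b-x}.$$
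By Fubini's theorem, $\int(\Phi_a+\Phi_b)\,dt'\le CT_0\delta$. We can thus choose $t_1,t_2$ so that $\Phi_a(t_1)+\Phi_b(t_2)\le C\delta$. ∎

## 3 - Expansive solutions

In this section and the next, (C) holds. Replacing $x$ by $-x$ if necessary, which preserves (C), we assume $\lambda_k(u^*)>0$.

Let $S(s)$ be the $k$-th Hugoniot curve through $u^*$, parametrized by the speed $s=\lambda_k(u^*)+\sigma$. Then $\Delta\doteq S-u^*=2\sigma r_k+O(\sigma^2)$. Differentiating the identity $f(S)-f(u^*)=s\Delta$, and also expanding it about the point $S$, we find
$$(A(S)-s)\,S'=\Delta,\qquad(A(S)-s)\,\Delta=\tfrac12D^2f(\Delta,\Delta)+O(\sigma^3).$$
Therefore
$$l_i(S)\cdot S'=\frac{2\sigma^2\,l_i\cdot D^2f(r_k,r_k)+O(\sigma^3)}{(\lambda_i(S)-s)^2}.\tag{3.1}$$
By (C), all these numbers are positive for small $\sigma\ne0$ **of either sign**.

**Remark 1.** For the $p$-system and for (1.5), the vectors $D^2f(r_1,r_1)$ and $D^2f(r_2,r_2)$ are positive multiples of each other. Since $l_i\cdot D^2f(r_i,r_i)=1$, condition (C) holds.

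For a polytropic gas with sound speed $c$, set $\mu=(\gamma-1)/(\gamma+1)$ and $\pi=p/p^*$. On the third Hugoniot curve,
$$\frac{\rho^*}{\rho}=\frac{1+\mu\pi}{\pi+\mu},\qquad v-v^*=(\pi-1)\sqrt{\frac{(1-\mu)p^*}{(\pi+\mu)\rho^*}},$$
and hence
$$\Big(\rho c\,\frac{dv}{dp}\Big)^2-1=\frac{(\pi-1)^2\big[(1-3\mu)\pi-4\mu^2\big]}{4(1+\mu\pi)(\pi+\mu)^2}.$$
The form $l_1\cdot du$ is a positive multiple of $dv-dp/(\rho c)$. By (3.1), we thus have $l_1\cdot D^2f(r_3,r_3)>0$ exactly when $\mu<1/4$, that is, $\gamma<5/3$. The coefficient of the contact field is nonzero, because the entropy jump is exactly of third order.

Now fix a small $\sigma\neq0$, and set $s^\sharp=\lambda_k(u^*)+\sigma$, $u^\sharp=S(s^\sharp)$. For $(\bar u,s)$ near $(u^*,s^\sharp)$, the implicit function theorem gives a smooth map $H(\bar u,s)$ such that
$$f(H)-f(\bar u)=s\,(H-\bar u),\qquad H(u^*,s^\sharp)=u^\sharp,\qquad l_i(H)\cdot\partial_sH\ge c_0.\tag{3.2}$$

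To the left of a curve $x=\zeta(t)$ with Lipschitz speed $s(t)=\dot\zeta(t)$, we use $y=\zeta(t)-x$ as evolution variable. For $U(y,t)=u(t,\zeta(t)-y)$, the system becomes
$$U_y+\big(s(t)-A(U)\big)^{-1}U_t=0,\tag{3.3}$$
with characteristic speeds $\mu_i=1/(s-\lambda_i(U))$.

We let $U$ range in a small ball around $u^\sharp$, with data in the concentric ball of half the radius, and we assume $|s-s^\sharp|\le r$. The radius and $r$ are chosen so small that the $\mu_i$ have disjoint ranges, and each $\mu_i^2$ stays within a factor $2$ of its value $\bar a_i$ at $(u^\sharp,s^\sharp)$. Given data on an interval $I=[t_-,t_+]$, and $\hat\mu>\max|\mu_i|$, we work on the trapezoid
$$D_Y\doteq\{0\le y\le Y,\quad t_-+\hat\mu y\le t\le t_+-\hat\mu y\}.$$
Lipschitz data determine a unique local Lipschitz solution. It can be continued as long as its gradient is bounded and its values stay inside the ball. The constants in Lemmas 3 and 4 do not depend on $I$, on $Y$, or on the Lipschitz norms.

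Following John [10], set $w_i\doteq l_i(U)\cdot U_t$, so that $l_i\cdot dU=w_i\,(dt-\mu_i\,dy)$. Then
$$(l_j\cdot dU)\wedge(l_h\cdot dU)=(\mu_h-\mu_j)\,w_jw_h\;dy\wedge dt.\tag{3.4}$$
The exterior derivative of $l_i\cdot dU$ is a combination of these forms. Hence, in the sense of distributions,
$$\partial_yw_i+\partial_t(\mu_iw_i)=G_i,\qquad|G_i|\le C\sum_{j<h}|w_jw_h|.$$

Let $t=X_i(y,\alpha)$ be the $i$-characteristic starting at $(0,\alpha)$. Set $J_i\doteq\partial_\alpha X_i>0$ and $W_i\doteq J_iw_i$. Along almost every $i$-characteristic,
$$\dot W_i=J_iG_i,\qquad\dot J_i=(a_iw_i+b_i)J_i,\qquad\dot w_i=-a_iw_i^2-b_iw_i+G_i,\tag{3.5}$$
where the dot denotes $d/dy$. Here $a_i=\mu_i^2$ for a genuinely nonlinear field and $a_i=0$ otherwise, while
$$|b_i|\le C\beta_i,\qquad\beta_i\doteq|s'(t)|+\sum_{j\ne i}|w_j|.$$
The first estimate is a continuous version of Glimm's, as in [14].

**Lemma 3.** *Let $U$ be a Lipschitz solution on $D_Y$, and assume that $E\doteq\int_I\big(|U_t(0,t)|+|s'(t)|\big)\,dt$ is small. Then*
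$$Q\doteq\iint_{D_Y}\sum_{j<h}|w_jw_h|\le CE^2,\qquad\int\beta_i\,dy\le CE\tag{3.6}$$
*along almost every $i$-characteristic. The total variation of $U$ along each line where $y$, $t$ or $x$ is constant is at most $CE$.*

**Proof.** Let $\alpha_j(y,t)$ be the foot of the $j$-characteristic through $(y,t)$. Then $l_j\cdot dU=W_j\,d\alpha_j$. By (3.5),
$$N_j\doteq\int\sup_y|W_j(y,\alpha)|\,d\alpha\le C(E+Q).$$
Two characteristics of different families cross at most once. Using $(\alpha_j,\alpha_h)$ as coordinates in (3.4), we obtain $\iint|w_jw_h|\le CN_jN_h$. Thus $Q\le C(E+Q)^2$. Since $Q$ is continuous in $Y$ and vanishes at $Y=0$, it follows that $Q\le CE^2$ and $N_j\le CE$.

The $i$-characteristics with $i\ne j$, and the lines in the statement, meet each $j$-characteristic transversally and at most once. Along almost every such curve, $\int|l_j\cdot dU|\le N_j$. The bound on the variation extends to all the lines by lower semicontinuity. Finally, $\int|s'|\,dy\le CE$ along characteristics, because $|\mu_i|\ge c_0$. ∎

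In particular, for small $E$ the solution cannot leave the ball.

We call $U$ *expansive* if $w_i\ge0$ for all $i$. For such a solution we define the *production*
$$P(\alpha)\doteq\sum_iP_i(\alpha),\qquad P_i(\alpha)\doteq\int J_i\sum_{j<h}w_jw_h\;dy,$$
where the integral is taken along the part of $X_i(\cdot,\alpha)$ inside $D_Y$. By (3.5) and (3.6),
$$W_i(y,\alpha)\ge w_i(0,\alpha)-CP(\alpha),\qquad\|P\|_{\mathbf L^1}\le CE^2.\tag{3.7}$$

**Lemma 4.** *Let $U$ be an expansive Lipschitz solution on $D_Y$, with $E$ small and $w_i(0,\cdot)\le M$ for all $i$. Then*
$$w_i\le CM,\qquad a_iw_i\le 6/y,\qquad J_i\le C(1+My),\qquad\|P\|_{\mathbf L^\infty}\le CEM.\tag{3.8}$$

**Proof.** Set $y_0\doteq1/(M\max_i\bar a_i)$. For the genuinely nonlinear fields define $q_i\doteq\bar a_i(y+y_0)w_i$, and let $\Lambda$ be their common essential supremum.

Consider a product $w_jw_h$ with $j\ne h$. If it does not contain the factor $w_i$, it contains a genuinely nonlinear factor and another factor bounded by $\beta_i$. Here we use that at most one field is linearly degenerate. Hence, for every $i$,
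$$\sum_{j<h}w_jw_h\le C\beta_i\Big(w_i+\frac{\Lambda}{y+y_0}\Big).\tag{3.9}$$
For a genuinely nonlinear field, (3.5) now gives
$$\dot q_i\le\frac{q_i-q_i^2/2}{y+y_0}+C\beta_i\Lambda,\qquad q_i(0)\le1.$$
The first term is non-positive when $q_i\ge2$. Thus $\Lambda\le2+CE\Lambda$, and $\Lambda\le3$. For the linearly degenerate field, $\dot w_i\le C\beta_i(w_i+M)$. This proves the first two bounds.

Next, fix an $i$-characteristic, and let $R$ be the supremum of $W_i$ along it. From $\dot J_i=a_iW_i+b_iJ_i$ we obtain $J_i\le C(1+Ry)$. By (3.9),
$$P_i\le C\int\beta_i\Big(R+\frac{1+Ry}{y+y_0}\Big)\,dy\le CE\,(R+M).$$
Since $R\le M+CP_i$, we conclude that $R\le CM$ and $P_i\le CEM$. ∎

Lemma 3 also applies to the vertical line $\zeta\equiv b$, with $s\equiv0$ and $U$ in a fixed ball around $u^*$. The constants are then independent of $\sigma$.

**Lemma 5.** *There exists $\eta_0>0$, independent of $\sigma$, with the following property. Assign Lipschitz data near $u^*$ on the line $x=b$. Assume that $E\le\eta_0$, and that $|w_i|\le\eta_0$ on this line for the genuinely nonlinear fields. Then (1.1) has a Lipschitz solution on $\mathbb R\times[a,b]$ with these data, and $|w_i|\le2\eta_0$ for the same fields.*

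**Proof.** Let $\Lambda$ be the supremum of the genuinely nonlinear components $|w_i|$, up to a given $y\le b-a$. Bounding the products as in (3.9), we get
$$\Lambda\le\eta_0+C(b-a)\Lambda^2+CE\Lambda.$$
For small $\eta_0$, continuity in $y$ gives $\Lambda\le2\eta_0$. The linearly degenerate component satisfies $|\dot w_i|\le C\beta_i(|w_i|+\Lambda)$, so it remains bounded. Hence the solution extends up to $x=a$. ∎

## 4 - Proof of Theorem 1

Keep $\sigma$ fixed, and so small that $s^\sharp>(b-a)/T_0$. Let $\bar u,t_1,t_2$ be as in Lemma 2. Denote by $\hat t$ the point of $[t_1+L\nu,t_2-L\nu]$ closest to $t$. The next lemma is the main step.

**Lemma 6.** *Fix $Y>0$ and an interval $I\supset[0,T_0]$ of length greater than $2\hat\mu Y$. If $\delta$ is small enough, the following holds for every small $\nu$. There is a curve $\zeta$ on $I$, with Lipschitz speed $s=\dot\zeta$ and*
$$\zeta(t_1)=a,\qquad\zeta(t_2)=b,\qquad|s-s^\sharp|\le r,$$
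*such that (3.3) has an expansive Lipschitz solution on $D_Y$ with data*
$$U(0,t)=H\big(\bar u^\nu(\hat t,\zeta(\hat t)),\,s(t)\big).\tag{4.1}$$
*Moreover $E\le C\delta$. Neither $C$ nor the bound on $\delta$ depends on $\nu$.*

**Proof. 1.** Our unknown is the acceleration of the curve, taken in the set
$$\mathcal M\doteq\Big\{m\in\mathbf L^\infty(I)\,;\ \ 0\le m\le M,\ \ \int_Im\le\varepsilon\Big\},$$
where $M$ and $\varepsilon\le r/2$ will be chosen below. On $\mathcal M$, weak$^*$ convergence is equivalent to uniform convergence of primitives. We can thus regard $\mathcal M$ as a compact convex subset of a Banach space.

For $m\in\mathcal M$, let $\zeta_m$ solve $\ddot\zeta=m$ with $\zeta(t_1)=a$, $\zeta(t_2)=b$. Then $|\dot\zeta_m-s^\sharp|\le r$. Set $d_m(t)\doteq g_\nu(t,\zeta_m(t))$ on $[t_1+L\nu,t_2-L\nu]$, and $d_m\doteq0$ elsewhere. By (2.1), (2.2) and (3.2), the data (4.1) satisfy
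$$c_0m-Cd_m\le w_i(0,\cdot)\le C(m+d_m),\qquad\int_Id_m\le C\delta,\qquad E\le C(\varepsilon+\delta).\tag{4.2}$$

Let $Y(m)$ be the supremum of all $y\le Y$ such that these data have an expansive Lipschitz solution on $D_y$. Set $Y(m)=0$ if there is none. By Lemma 4, a positive supremum is attained. Let $P_m$ be the production on $D_{Y(m)}$, with $P_m=0$ if $Y(m)=0$, and define
$$R_m\doteq K(\delta+d_m+P_m).$$
By (3.7) and (4.2), we can fix $K$ so that
$$m\ge R_m\quad\Longrightarrow\quad W_i\ge\delta\ \text{ on }D_{Y(m)},\ \text{ for all }i.\tag{4.3}$$

Next take $\varepsilon=K_1\delta$, with $K_1\geq1$ so large that $K\int_I(\delta+d_m)\le\varepsilon/4$. Take $M\ge4K(\delta+\sup g_\nu)$. By (3.7) and (3.8), we have $\|P_m\|_{\mathbf L^1}\le C\varepsilon^2$ and $\|P_m\|_{\mathbf L^\infty}\le C\varepsilon M$. Hence, for $\delta$ small independently of $\nu$,
$$0\le R_m\le M/2,\qquad\int_IR_m\le\varepsilon/2\qquad\text{for all }m\in\mathcal M.\tag{4.4}$$

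**2.** We claim that, if $m_p\to m$ in $\mathcal M$ and $R_{m_p}\rightharpoonup R$ weakly$^*$, then
$$R\le R_m.\tag{4.5}$$
The curves converge in $\mathcal C^1$, so $d_{m_p}\to d_m$ uniformly. Taking a subsequence, assume $Y(m_p)\to Y'$. If $Y'=0$, then $P_{m_p}\to0$ in $\mathbf L^1$, and the claim is clear.

Otherwise, the corresponding solutions $U_p$ are equi-Lipschitz by Lemma 4. A subsequence converges uniformly to an expansive solution on $D_{Y'}$, with the data determined by $m$. By uniqueness, $Y(m)\ge Y'$.

By (3.4), each product $w_jw_h$ with $j\ne h$ is a combination of the $2\times2$ minors of $\nabla U$, with coefficients continuous in $(U,s)$. Minors are weakly$^*$ continuous, so these products converge weakly$^*$. The feet $\alpha_i^p$ of the characteristics converge uniformly. For every continuous $\psi\ge0$ we obtain
$$\int_IP_{m_p}\psi=\sum_i\iint_{D_{Y(m_p)}}\psi(\alpha_i^p)\sum_{j<h}w_j^pw_h^p\ \longrightarrow\ \sum_i\iint_{D_{Y'}}\psi(\alpha_i)\sum_{j<h}w_jw_h\ \le\ \int_IP_m\psi.$$
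This proves (4.5).

**3.** Consider the multifunction
$$\mathcal F(m)\doteq\{m'\in\mathcal M\,;\ m'\ge R_m\}.$$
Its values are closed and convex, and they are nonempty by (4.4). We show that it is lower semicontinuous.

Let $m_p\to m$ and $m'\in\mathcal F(m)$. Along a subsequence, $R_{m_p}\rightharpoonup R$, and $R\le m'$ by (4.5). The function $\vartheta\doteq(m'-R)/(M-R)$ takes values in $[0,1]$. Define
$$m_p'\doteq R_{m_p}+\kappa_p\,\vartheta\,(M-R_{m_p}),$$
where $\kappa_p$ is the largest number in $[0,1]$ for which $\int m_p'\le\varepsilon$. Since $\int R_{m_p}\le\varepsilon/2$ and $\int m'\le\varepsilon$, we have $\kappa_p\to1$. Therefore $m'_p\in\mathcal F(m_p)$ and $m'_p\to m'$, as required.

By Michael's theorem [13], a lower semicontinuous multifunction on a metric space, with nonempty closed convex values in a Banach space, has a continuous selection. Applying Schauder's theorem to such a selection, we obtain $m\in\mathcal M$ with $m\ge R_m$.

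**4.** For this $m$, (4.3) and the bound on $J_i$ show that all the $w_i$ have a positive lower bound on $D_{Y(m)}$. If $Y(m)<Y$, the Lipschitz solution can be continued slightly further. By (3.5), the $w_i$ have bounded derivatives along characteristics, so they remain positive for a short while. This contradicts the definition of $Y(m)$. Hence $Y(m)=Y$. ∎

**Lemma 7.** *There exist $T_1>T_0$ and $C_1$ such that, for every small $\sigma\ne0$, the following holds for all sufficiently small $\delta$. Let $\bar u$ be as in Lemma 2. Then there is a weak solution $u$ on $[0,T_1]\times[a,b]$, with $N(u)\le C_1|\sigma|$, and a Lipschitz curve $\zeta$ from $(t_1,a)$ to $(t_2,b)$, such that:*

*(i) $u=\bar u$ on the right of the curve, including all times $t<t_1$.*

*(ii) On the left of the curve, including all times $t>t_2$, the only jumps of $u$ are contact discontinuities, and $|u-u^\sharp|\le Cr+C\delta$.*

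*(iii) $u$ is constant for $t\ge T_1-1$.*

*Here $r$ can be taken arbitrarily small, once $\sigma$ is fixed.*

**Proof.** Let $\zeta_\nu$ and $V_\nu(t,x)=U(\zeta_\nu(t)-x,\,t)$ be given by Lemma 6. The parameters $Y,I$ will be specified shortly. Since $l_i\cdot\partial_tV_\nu=-\lambda_i\mu_iw_i$, Lemma 4 gives, for the genuinely nonlinear fields,
$$|l_i\cdot\partial_tV_\nu|\le\frac{6\,|\lambda_i|\,|s-\lambda_i|}{\zeta_\nu(t)-x}.\tag{4.6}$$
The numerator is bounded independently of $\sigma$, and $\dot\zeta_\nu\ge\lambda_k(u^*)/2$. We can thus fix $t_3>T_0$, independent of $\sigma$, so that the right hand side is at most $\eta_0$ for $t\ge t_3$ and $x\le b$. Set
$$\tau\doteq\frac{2(b-a)}{\min_i|\lambda_i(u^*)|},\qquad T_1\doteq t_3+3\tau+1.$$
Choose $Y$ and $I$ so large that $D_Y$ covers the whole part of $[0,T_1]\times[a,b]$ to the left of the curve. Then choose $\delta$.

We now exchange the roles of $t$ and $x$, as in [11]. Take the trace $V_\nu(t,b)$ for $t\in[t_3,t_3+2\tau]$, and extend it continuously by constants. By Lemma 3 its variation is at most $C\delta$. Lemma 5 yields a Lipschitz solution $\tilde V_\nu$ with these data on $x=b$.

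Every characteristic crosses $[a,b]$ in time less than $\tau$. Hence $\tilde V_\nu=V_\nu$ at $t=t_3+\tau$, and $\tilde V_\nu$ is constant for $t\ge t_3+3\tau$. We replace $V_\nu$ by $\tilde V_\nu$ for $t\ge t_3+\tau$.

By Lemma 3, the functions $V_\nu(t,\cdot)$ have total variation at most $C\delta$. Moreover $|\partial_tV_\nu|\le C|\partial_xV_\nu|$. Along a subsequence, $\zeta_\nu\to\zeta$ uniformly and $V_\nu\to V$ a.e. By (3.2), (4.1) and (2.2), Lemma 1 applies and gives a weak solution $u$. Its size is at most $C_1|\sigma|$, if $r$ and $\delta$ are small enough in terms of $\sigma$.

It remains to examine the jumps of $V$. Away from the curve, the genuinely nonlinear components of $\nabla V_\nu$ are bounded uniformly in $\nu$, by Lemmas 4 and 5. If no field is linearly degenerate, $V$ is therefore locally Lipschitz. Otherwise, let $\Psi$ consist of $n-1$ independent first integrals of the linearly degenerate eigenvector. Then $\Psi(V)$ is locally Lipschitz. The two sides of any jump thus lie on the same integral curve of that eigenvector, and the jump is a contact discontinuity. ∎

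**Proof of Theorem 1.** Given $\eta$, fix a small $\sigma>0$ and apply Lemma 7 to $\bar u=u^0$. Along the curve, the left state is close to $u^\sharp$ and the right state is close to $u^*$. Since
$$\lambda_k(u^\sharp)>s^\sharp>\lambda_k(u^*),$$
this jump is a Lax shock when $r$ and $\delta$ are small. We obtain an entropy weak solution which equals $u^0$ for small times and becomes a constant $\omega^0$ by time $T_1$.

Next, apply Lemma 7 with $-\sigma$ in place of $\sigma$ to the reversal of $u^1$. Take the reversal of the resulting solution, placed on $[T-T_1,T]$. It starts from a constant $\omega^1$, and it coincides with $u^1$ on the left of a curve, in particular for $t$ near $T$. On the right of this curve it has only contact discontinuities.

Along the curve, the left state is now close to $u^*$ and the right state is close to the new $u^\sharp$. For the negative parameter we have
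$$\lambda_k(u^*)>s^\sharp>\lambda_k(u^\sharp),$$
so this jump is again a Lax shock. The reversed solution is therefore entropy admissible.

Finally, $\omega^0$ and $\omega^1$ lie within $C_1\sigma$ of $u^*$. By [5, Lemma 1] they can be joined in time $2\tau$, by a solution of size $O(\sigma)$. Concatenating the three solutions proves the theorem. The total time $T=2T_1+2\tau$ does not depend on $\sigma$, hence not on $\eta$. ∎

## 5 - Proof of Theorem 2

For large solutions we have no bound on the variation along a prescribed curve. The following lemma will select a suitable one.

**Lemma 8.** *Let $Z=(Z^t,Z^x,Z^\theta)$ be a smooth vector field near a closed box $B=[t',t'']\times[a',b']\times I$, with $Z^t>0$. Let $\Sigma$ be the union of the four faces on which $t$ or $\theta$ is constant. Assume*
$$\int_{\{x=b'\}}Z^x>\int_\Sigma|Z\cdot\mathbf n|+\int_B|\operatorname{div}Z|.\tag{5.1}$$
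*Then some integral curve of $Z$ runs inside $B$ from the face $x=a'$ to the face $x=b'$.*

**Proof.** From each point of the face $x=b'$ where $Z^x>0$, follow the flow backward until it first meets $\partial B$. This happens because $Z^t>0$. Distinct starting points give disjoint arcs. By Sard's theorem, for almost every starting point the arc ends transversally, in the interior of a face.

Suppose that no arc ends on $x=a'$. By Liouville's formula along these flow tubes, the outflow through $x=b'$ is at most the sum of the inflow through the same face, the inflow through $\Sigma$, and $\int_B|\operatorname{div}Z|$. This contradicts (5.1). ∎

Write $m=\rho v$, $F=\rho v^2+p(\rho)$, $\kappa=(\gamma-1)/2$ and $c=\rho^\kappa$. The Riemann invariants $z=v-c/\kappa$ and $w=v+c/\kappa$ are transported with the respective speeds
$$\lambda_1=v-c=\frac{(1+\kappa)z+(1-\kappa)w}2,\qquad\lambda_2=v+c=\frac{(1-\kappa)z+(1+\kappa)w}2.$$

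Let $\bar u=(\bar\rho,\bar v)$ satisfy the first two bounds in (1.6). These define a convex set in the conserved variables. For large $|\theta|$, let $H(\bar u,\theta)=(\rho,\theta)$ be the state with velocity $\theta$ on the second Hugoniot curve through $\bar u$, and let $s$ be the corresponding speed. Thus $\rho-\bar\rho$ has the sign of $\theta$, and
$$(\theta-\bar v)^2=\big(p(\rho)-p(\bar\rho)\big)\Big(\frac1{\bar\rho}-\frac1\rho\Big),\qquad s=\theta+\frac{\bar\rho\,(\theta-\bar v)}{\rho-\bar\rho}.\tag{5.2}$$
The jump with $H$ on the left and $\bar u$ on the right dissipates energy if $\theta>0$. In that case $\lambda_1(H)<s<\lambda_2(H)$. It produces energy if $\theta<0$.

As $\theta\to+\infty$, $\rho$ is comparable to $\theta^{2/\gamma}$. As $\theta\to-\infty$, it is comparable to $\theta^{-2}$. Apply $\rho\,\partial_\rho$ to the logarithm of the right hand side of the first equation in (5.2). The result tends to $\gamma$ and to $-1$ in these two limits, while the derivative of the same logarithm with respect to $\bar\rho$ stays bounded. Hence
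$$|\nabla_{\bar u}\rho|+|\theta\,\partial_\theta\rho|\le C\rho.\tag{5.3}$$

We consider two cases, with $\Theta$ large. In each, $\hat c$ is the maximum sound speed of $H(\bar u,\theta)$ for $\theta\in I$.

- **Case (+):** $I=[\Theta,\,\Theta+\Theta/\gamma]$, so that $\hat c=O(\Theta^{1-1/\gamma})$. The solution $\bar u$ is $u^0$.
- **Case (−):** $I=[-\Theta-\Theta/\gamma,\,-\Theta]$, so that $\hat c=O(\Theta^{1-\gamma})$. The solution $\bar u$ is the reversal of $u^1$, restricted to $t\in[0,T_2+2]$, where $T_2$ will be chosen below.

In case (−) we assume for the moment that
$$\int_a^b\int_1^{1+T_2}\bar m\;dt\,dx\ge0.\tag{5.4}$$
Set $a_\nu=a+3\nu$ and $b_\nu=b-3\nu$.

**Lemma 9.** *One can choose $\Theta$ and $T_2$, depending only on $M,T_0,\gamma,b-a$, so that the following holds in both cases. For every small $\nu$ there are smooth functions $\zeta:[t_1,t_2]\to[a_\nu,b_\nu]$ and $\theta:[t_1,t_2]\to I$, with $\zeta(t_1)=a_\nu$ and $\zeta(t_2)=b_\nu$, such that:*

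*(i) The Riemann invariants $z_0(t),w_0(t)$ of the state $H\big(\bar u^\nu(t,\zeta(t)),\theta(t)\big)$ are nondecreasing.*

*(ii) The integral $\int_{t_1}^{t_2} g_\nu(t,\zeta(t))\,dt$ is bounded independently of $\nu$.*

*(iii) In case (+), $\dot\zeta=s$ and $[t_1,t_2]\subset[T_0/3,2T_0/3]$. In case (−), $\dot\zeta=s+O(\nu g_\nu)$ and $[t_1,t_2]\subset[1,1+T_2]$, while $|\dot\zeta|\le C$ independently of $\Theta$.*

**Proof.** Below, $\rho$ and $s$ are evaluated at $(\bar u^\nu(t,x),\theta)$, and the constants do not depend on $\Theta$ or $\nu$. Along any curve $(\zeta(t),\theta(t))$, (2.1) and (5.3) give
$$|\dot c|\le C\hat c\,\Big(|\dot\theta|/\Theta+(1+|\dot\zeta|)\,g_\nu\Big).$$
We have $\dot z_0=\dot\theta-\dot c/\kappa$, $\dot w_0=\dot\theta+\dot c/\kappa$, and $\hat c=o(\Theta)$. Hence (i) holds as soon as
$$\dot\theta\ge C\hat c\,(1+|\dot\zeta|)\,g_\nu,\tag{5.5}$$
for a suitable $C$. Since $\theta$ stays in $I$, (5.5) also implies (ii).

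*Case (+).* On the box $[T_0/3,2T_0/3]\times[a_\nu,b_\nu]\times I$, take
$$Z\doteq\big(1/s,\ 1,\ K\hat c\,g_\nu\big).$$
Its integral curves satisfy $\dot\zeta=s\ge\Theta$, and (5.5) holds if $K$ is large.

The flux through $x=b_\nu$ equals $T_0\Theta/(3\gamma)$. Since $\iint g_\nu\le C$, the faces in $\Sigma$ contribute $O(1+\hat c)$. By (5.2) and (5.3) we have $|\nabla_{\bar u}s|\le C\Theta$. Hence $|\operatorname{div}Z|=|\partial_t(1/s)|\le Cg_\nu/\Theta$, whose integral over the box is $O(1)$. For large $\Theta$, Lemma 8 applies.

*Case (−).* Set $h\doteq\bar m^\nu-\theta\bar\rho^\nu$, which is comparable to $\Theta$. The Rankine-Hugoniot equations give
$$s\,h=F(\bar u^\nu)-\theta\bar m^\nu-p(\rho).$$
On the box $[1,1+T_2]\times[a_\nu,b_\nu]\times I$, take
$$Z\doteq\big(h,\ \ F(\bar u)^\nu-\theta\bar m^\nu-p(\rho),\ \ K\hat c\,h\,g_\nu\big).$$
Its integral curves satisfy $|\dot\zeta|\le C$. By (2.1), they also satisfy $\dot\zeta=s+O(\nu g_\nu)$. Again (5.5) holds if $K$ is large.

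The mollified conservation laws for mass and momentum cancel the main terms of the divergence, leaving
$$\operatorname{div}Z=-\partial_xp(\rho)-K\hat c\,\bar\rho^\nu g_\nu=O(\hat c)\,g_\nu.$$
Here we used (5.3) and $p(\rho)\le\hat c$. Since $\iint g_\nu\le CT_2$, the right hand side of (5.1) is at most
$$C\Theta^2+C\hat c\,\Theta T_2.$$

By conservation of mass, the integral $\int_1^{1+T_2}\bar m^\nu(t,x)\,dt$ has bounded derivative in $x$, uniformly in $T_2$. By (5.4), it is therefore at least $-C$ at $x=b_\nu$, for small $\nu$. Moreover $F(\bar u)^\nu\ge p(1/M)$. The left hand side of (5.1) is thus at least
$$\frac\Theta\gamma\Big(\frac{p(1/M)}2\,T_2-C\Theta\Big).$$
Choose $T_2=C_2\Theta$ with $C_2$ large, and then choose $\Theta$ so large that $\hat c$ is small. Then (5.1) holds, and Lemma 8 gives the desired curve. ∎

We extend $\zeta$ linearly to all $t\in\mathbb R$, with continuous derivative, and we extend $z_0,w_0$ by constants. Notice that $\dot\zeta(t_1)\ge0$ and $\dot\zeta(t_2)\ge0$, so the extended curve does not re-enter $]a_\nu,b_\nu[$.

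**Lemma 10.** *For large $\Theta$, in both cases, (1.5) has a locally Lipschitz solution with $\rho>0$ on the region $x\le\zeta(t)$, whose Riemann invariants equal $z_0,w_0$ on the curve. The functions $z,w$ are monotone in $x$ and take values in the ranges of $z_0,w_0$.*

*For $t\ge t_2+2(b-a)/\Theta$ and $x\in[a,b_\nu]$, the solution is constant. This constant lies in a compact subset, independent of $\nu$, of $\{\rho>0,\ \lambda_1>0\}$ in case (+), and of $\{\rho>0,\ \lambda_2<0\}$ in case (−).*

**Proof.** *Case (−).* We solve the diagonal system for $z,w$, with $y=\zeta(t)-x$ as evolution variable. This is possible as long as $z_x,w_x$ are bounded and $\dot\zeta-\lambda_i\ge\Theta/2$. Characteristics and particle paths then leave the curve as time increases.

On the curve we have $(\dot\zeta-\lambda_1)z_x=\dot z_0\ge0$, and similarly $w_x\ge0$. Along 1-characteristics,
$$\frac d{dt}z_x=-\frac{z_x}2\big[(1+\kappa)z_x+(1-\kappa)w_x\big],$$
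and $w_x$ satisfies the symmetric equation along 2-characteristics. Hence both derivatives remain non-negative.

Let $\Lambda$ be their common supremum and $\Lambda_0$ their supremum on the curve. The right hand side above is non-positive whenever $z_x\ge\frac{|1-\kappa|}{1+\kappa}\Lambda$, and likewise for $w_x$. Thus $\Lambda\le\max\{\Lambda_0,\frac{|1-\kappa|}{1+\kappa}\Lambda\}$, which gives $\Lambda\le\Lambda_0$.

Along particle paths, $\dot c=-\kappa c\,(z_x+w_x)/2$. Therefore $0<c\le\hat c$, and $\lambda_i\le-\Theta+O(\hat c)$. The solution thus exists for all $y\ge0$.

At the points indicated in the statement, both backward characteristics meet the curve after time $t_2$. The solution there has the invariants $(z_0(t_2),w_0(t_2))$.

*Case (+).* We use characteristic coordinates $\alpha\le\beta$, setting $z=z_0(\alpha)$ and $w=w_0(\beta)$. By monotonicity,
$$c=\frac\kappa2\big(w_0(\beta)-z_0(\alpha)\big)$$
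is bounded below by its minimum on the curve. Moreover $c\le\Theta/4+O(\hat c)$, so that $\lambda_1\ge\Theta/2$.

We look for functions $t,x$ of $(\alpha,\beta)$ with $x_\beta=\lambda_1t_\beta$ and $x_\alpha=\lambda_2t_\alpha$, and with $(t,x)=(\alpha,\zeta(\alpha))$ on the diagonal. For $\mathsf A=t_\alpha$ and $\mathsf B=t_\beta$, the compatibility conditions form the linear system
$$\mathsf A_\beta=\mathsf B_\alpha=\frac{1+\kappa}{4c}\Big(\dot z_0(\alpha)\,\mathsf B-\dot w_0(\beta)\,\mathsf A\Big).$$
The data on the diagonal are
$$\mathsf A=\frac{\dot\zeta-\lambda_1}{2c}>0,\qquad\mathsf B=\frac{\lambda_2-\dot\zeta}{2c}>0.$$

We integrate $\mathsf A$ in the direction of increasing $\beta$, and $\mathsf B$ in the direction of decreasing $\alpha$. In these directions the coupling coefficients are non-negative. Picard iteration therefore gives a global positive solution. Since $\dot z_0$ and $\dot w_0$ are integrable, $\mathsf A$ and $\mathsf B$ have a positive lower bound.

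It follows that each level set $\{t=\bar t\}$ is the graph of a decreasing function $\beta(\alpha)$, for $\alpha\le\bar t$. Along this graph, $dx=2c\,\mathsf A\,d\alpha$, so $x$ increases from $-\infty$ to $\zeta(\bar t)$. The map $(\alpha,\beta)\mapsto(t,x)$ is thus a locally bi-Lipschitz bijection onto $\{x\le\zeta(t)\}$. It defines the required solution, with $z,w$ monotone in $x$.

At the points indicated in the statement we have $\beta\ge t>t_2$. Since $\lambda_1\ge\Theta/2$, the backward 1-characteristic meets the curve before time $t_1$. The solution there has the invariants $(z_0(t_1),w_0(t_2))$. ∎

**Proof of Theorem 2.** Fix $\Theta$ and $T_2$ as above. The symmetry $(x,v)\mapsto(a+b-x,\,-v)$ preserves entropy solutions and changes the sign of the integral in (5.4). We may thus assume that (5.4) holds.

The invariants given by Lemma 10 are uniformly bounded and monotone in $x$, and they satisfy $|z_t|+|w_t|\le C(|z_x|+|w_x|)$. Along a subsequence $\nu\to0$ they converge a.e., and the curves converge uniformly. The limits are continuous in time with values in $\mathbf L^1$. The conserved variables, the energy and their fluxes are continuous functions of $(z,w)$, up to the vacuum. By Lemma 9, we can apply Lemma 1.

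In case (−), both $\bar u$ and the jump along the curve produce energy, and so does the limit. Its reversal is an entropy solution. This solution starts from a constant $\omega^1$ with $\lambda_2(\omega^1)<0$, and it coincides with $u^1$ near the final time.

In case (+), the limit is an entropy solution which equals $u^0$ for small times and becomes constant within a bounded time. Using the mirror image of this construction, we reach a constant $\omega^0$ with $\lambda_2(\omega^0)<0$.

Both constants lie in a fixed compact subset of $\{c>0,\ v+c<0\}$, which we may take convex in the variables $(v,c)$. No characteristic speed vanishes there. By [5, Lemma 1], $\omega^0$ can be steered to $\omega^1$ in a uniformly bounded time. Concatenating the three solutions, and waiting at a constant state if necessary, we obtain (1.4) with $T$ depending only on $M$, $T_0$, $\gamma$ and $b-a$. ∎

## References

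[1] D. Amadori and R. M. Colombo, Continuous dependence for $2\times2$ conservation laws with boundary, *J. Differential Equations* **138** (1997), 229-266.

[2] F. Ancona and G. M. Coclite, On the attainable set for Temple class systems with boundary controls, *SIAM J. Control Optim.* **43** (2005), 2166-2190.

[3] F. Ancona and A. Marson, On the attainable set for scalar nonlinear conservation laws with boundary control, *SIAM J. Control Optim.* **36** (1998), 290-312.

[4] A. Bressan, *Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem*, Oxford University Press, 2000.

[5] A. Bressan and G. M. Coclite, On the boundary control of systems of conservation laws, *SIAM J. Control Optim.* **41** (2002), 607-622.

[6] A. Bressan and C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, *Arch. Ration. Mech. Anal.* **247** (2023); arXiv:2305.17203.

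[7] C. Donadello and V. Perrollaz, Exact controllability to trajectories for entropy solutions to scalar conservation laws in several space dimensions, arXiv:1903.07430.

[8] O. Glass, On the controllability of the 1-D isentropic Euler equation, *J. Eur. Math. Soc.* **9** (2007), 427-486.

[9] O. Glass, On the controllability of the non-isentropic 1-D Euler equation, *J. Differential Equations* **257** (2014), 638-719.

[10] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* **27** (1974), 377-405.

[11] T. Li and B. Rao, Exact boundary controllability for quasi-linear hyperbolic systems, *SIAM J. Control Optim.* **41** (2003), 1748-1755.

[12] T. Li and L. Yu, Local exact boundary controllability of entropy solutions to linearly degenerate quasilinear hyperbolic systems of conservation laws, *ESAIM Control Optim. Calc. Var.* **24** (2018), 793-810.

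[13] E. Michael, Continuous selections I, *Ann. of Math.* **63** (1956), 361-382.

[14] M. Schatzman, Continuous Glimm functionals and uniqueness of solutions of the Riemann problem, *Indiana Univ. Math. J.* **34** (1985), 533-589.

[15] Y. Zhuo, Z. Liu and F. Huang, A geometric characterization of boundary controllability for hyperbolic conservation laws, arXiv:2612.50524.

[16] Y. Zhuo, Z. Liu and F. Huang, Exact boundary controllability of the one-dimensional full Euler equations for all adiabatic exponents, arXiv:2612.36716.
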